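\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ab}{Ab}
\DeclareMathOperator{\FP}{FPdim}
\DeclareMathOperator{\dist}{dist}
\newcommand{\one}{\mathbf 1}
\newcommand{\F}{\mathbb F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\ep}{\epsilon}

\title{Stable reduction for modular categories and conformal embeddings}
\author{Claude}
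\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a stable reduction theorem for modular categories. If a modular category over $\overline{\mathbb Q}_p$ has an integral form, then it is the generic fibre of a flat family whose special fibre is a finite tensor category in characteristic $p$. The same holds for the modules over any of its connected \'etale algebras. The theorem applies to $\cC(\mathfrak g,k)$ for all $\mathfrak g$, $k$ and $p$, so every conformal embedding has a version over a finite field of any given characteristic. Edie-Michell and Snyder suggested such versions as a route to an abelian envelope of their interpolation category $\cE_q$. We also settle their question about this envelope: it does not exist when $q$ is a root of unity with $q^4\ne1$.
\end{abstract}
\maketitle

\section{Introduction}

The representations of a finite group can be reduced modulo any prime. The result is usually not semisimple, but it is always a finite tensor category. For a general fusion category there is no group algebra to reduce, and the $6j$-symbols have denominators. Etingof and Gelaki \cite{EG} studied the primes at which a semisimple reduction exists, and showed that the Verlinde categories $\cC(\mathfrak g,k)$ have bad primes. For $\mathfrak g=\mathfrak{sl}_2$, non-semisimple reductions are given by the higher Verlinde categories of Benson, Etingof and Ostrik \cite{BEO} and their mixed versions \cite{Dec}. Coulembier, Etingof and Newton \cite{CEN} treat other groups when $p$ is large compared with the Coxeter number. These constructions find the projective objects among tilting modules.

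In \cite{EMS}, Edie-Michell and Snyder construct a category $\cE_q$ interpolating the quantum subgroups attached to $\mathcal V(\mathfrak{sl}_N,N)\subset\mathcal V(\mathfrak{so}_{N^2-1},1)$. Its structure is studied in \cite{EW}, and other classical types in \cite{Berg}. They ask whether $\cE_q$ has an abelian envelope at $q=e^{2\pi i/4N}$, and propose constructing conformal embeddings over finite fields in order to take a limit as in \cite{Har}. The primes of interest divide $2N$, so they do not exceed the Coxeter number. In this paper we construct reductions at all primes, for all conformal embeddings, and we answer the question about envelopes.

We first make the notion of reduction precise. Let $K$ be an algebraically closed valued field with valuation ring $\cO$ and residue field $\F$. We write $\Ab$ for the additive and idempotent completion.

\begin{defn}\label{def:model}
A \emph{model} of a fusion category $\cC$ over $K$ is an $\cO$-linear rigid monoidal category $\cM$, whose Hom modules are free of finite rank, with an object $P\neq0$ such that:
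\begin{enumerate}[(a)]
\item every object is a summand of a sum of copies of $\one$ and $P$, and $P\otimes P$ and the duals of $P$ lie in $\cP=\operatorname{add}(P)$;
\item $\Ab(\cM\otimes K)$ is monoidally equivalent to $\cC$;
\item the category $\cC_\F$ of finite-dimensional presheaves on $\cP\otimes\F$, with Day convolution, is a finite tensor category.
\end{enumerate}
We call $\cC_\F$ the \emph{special fibre}.
\end{defn}

Thus $\Lambda=\End(P)$ is an order, and $\cC$ and $\cC_\F$ are the categories of modules over $\Lambda\otimes K$ and $\Lambda\otimes\F$. For a finite group one takes $P=\cO G$. Our hypothesis is much weaker than having a model.

\begin{defn}\label{def:form}
A \emph{form} $\cL$ of a ribbon fusion category $\cB$ over $K$ consists of the following data.
\begin{itemize}
\item A set of \emph{colours}, each with an underlying object of $\cB$, such that every simple object underlies some colour.
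\item For all words $W,W'$ in the colours and their duals, an $\cO$-submodule $\cL(W,W')$ spanning $\Hom_\cB(W,W')$.
\end{itemize}
These modules must be closed under $\circ$ and $\otimes$, must contain the identities, the duality maps, and the braidings and twists with their inverses, and must satisfy $\cL(\one,\one)=\cO$.
\end{defn}

Equivalently, the colours and a spanning set of coupons can be chosen so that all closed ribbon graphs have integral values. Our first main result is the following.

\begin{thm}\label{thm:main}
Let $\cB$ be a modular fusion category over $\overline{\mathbb Q}_p$ which has a form. Then $\cB$ has a braided model. For every connected \'etale algebra $A\in\cB$ the category $\cB_A$ also has a model, whose special fibre is the category of modules over a simple commutative algebra in a special fibre $\cB_\F$. These models are defined over finite extensions of $\mathbb Q_p$.
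\end{thm}

Quantum groups have forms at every prime, so we obtain an unconditional statement.

\begin{cor}\label{cor:wzw}
Let $\mathfrak g$ be a simple Lie algebra, $k$ a positive level and $p$ any prime. Then $\cC(\mathfrak g,k)$ and all its quantum subgroups $\cC(\mathfrak g,k)_A$ have models at every place above $p$. In particular this holds for the category attached to any conformal embedding of $\mathcal V(\mathfrak g,k)$.
\end{cor}

The special fibres cannot be semisimple in general. For the embedding of \cite{EMS} with $N$ a power of $2$ and $p=2$, the generating simple object has dimension $2i/(q-q^{-1})$, which is not a unit.

By a tensor category we mean an abelian rigid monoidal category with $\End(\one)$ the ground field. An \emph{abelian envelope} of $\cE_q$ is a faithful linear monoidal functor to a tensor category, through which every other such functor factors by an exact monoidal functor. Our second main result shows that no limiting procedure can produce one.

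\begin{thm}\label{thm:env}
If $q$ is a root of unity with $q^4\ne1$, then $\cE_q$ has no abelian envelope. In particular $\cE_{e^{2\pi i/4N}}$ has none for $N\ge2$.
\end{thm}

The proof of Theorem~\ref{thm:main} uses no representation theory. We enlarge the form until it is maximal, so that it defines a multiplicative norm, in the spirit of \cite{Berk}. Modularity bounds the degeneracy of the trace pairing, and projective objects appear where that degeneracy is greatest. The main difficulty is to show that the extreme value is attained. For this we use a normed version of the bound on length by growth of permutation operators in \cite{CEO}. The passage from projective objects to a finite tensor category follows \cite{BEO,KMMZ,Str}.

Theorem~\ref{thm:env} comes from a self-embedding of $\cE_q$ which raises the isomeric rank by one. It is a Hecke--Clifford analogue of Jaeger's composition product \cite{Jae}, modelled on Olshanski's $R$-matrix \cite{Ol}. The obstruction resembles the $p$-adic dimensions of \cite{EHO}, and similar behaviour of Deligne categories in characteristic $p$ appears in \cite{Cou}.

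We do not prove that every modular category has a form. Our models are also non-constructive, and we make no claim of uniqueness.

\begin{question}
What are the simple objects and decomposition numbers of the special fibres of $\cC(\mathfrak g,k)$ when $p$ is smaller than the Coxeter number?
\end{question}

The paper is organised as follows. Section~\ref{sec:pre} collects background and introduces maximal forms. Section~\ref{sec:est} proves three estimates for their norms. In Section~\ref{sec:proj} we show that the extreme value is attained, and in Section~\ref{sec:models} we deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:wzw}. Section~\ref{sec:env}, which is independent of the others, proves Theorem~\ref{thm:env}.

\section{Preliminaries}\label{sec:pre}

\subsection{The coefficient field}
Until Subsection~\ref{sec:descent} we work over the field $K=\Omega_p\supset\overline{\mathbb Q}_p$ of \cite[Chapter 3]{Rob}. This is the field of bounded sequences in $\overline{\mathbb Q}_p$ modulo those tending to zero along a free ultrafilter. It is algebraically closed and spherically complete, with $|K|=\mathbb R_{\ge0}$. We use two standard properties.

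\begin{enumerate}[(K1)]
\item On a finite-dimensional space, every norm has an orthonormal basis, and two norms have a common orthogonal basis. The Hahn--Banach theorem holds. A nested family of non-empty bounded closed convex sets has non-empty intersection.
\item Consider a countable system of polynomial inequalities $|\phi(v)|\le1$ or $|\phi(v)|\ge1$ which forces $v\in K^r$ to be bounded. If it has a solution in a valued extension of $K$, then it has one in $K$.
\end{enumerate}

In (K2), finite subsystems are solvable because algebraically closed valued fields are model complete \cite{Robinson}. The whole system is then solvable by countable saturation of ultrapowers. A bar denotes reduction modulo the maximal ideal of $\cO$.

\subsection{Special fibres}
Suppose that $\cM$ satisfies Definition~\ref{def:model}(a). Day convolution is right exact. If $y(W)$ is the presheaf on $\bar\cP$ represented by $W\in\cM$, the co-Yoneda lemma gives $M\otimes y(W)=M(-\otimes W^*)$, and similarly on the other side. So $y(\one)$ is a unit, $y$ is monoidal, and projective presheaves are rigid.

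\begin{lem}\label{lem:crit}
Condition (c) holds if and only if $y(\one)$ is simple and $P\otimes M$, $M\otimes P$ are projective for all simple presheaves $M$.
\end{lem}
\begin{proof}
Necessity is standard. Conversely, $P\otimes-$ is exact, so $P\otimes M$ is projective for every $M$, and hence $P\otimes M\otimes-$ is exact. Since $P$ maps onto the unit, $P\otimes-$ kills no non-zero object. Hence $M\otimes-$ is exact, and likewise $-\otimes M$. Every object is a cokernel of a map between rigid objects, and for a biexact tensor product such cokernels are rigid.
\end{proof}

We will use two further results. The first is the theorem of \cite{KMMZ} on simple transitive $2$-representations of fiat $2$-categories, in the case we need.

\begin{thm}[{\cite[Theorem 2]{KMMZ}}]\label{thm:KMMZ}
Let $\mathcal N$ be a Hom-finite idempotent complete pivotal $\F$-linear category, with indecomposable unit and finitely many indecomposable objects. Let $\mathcal Q$ be a non-zero tensor ideal of objects, closed under summands. Suppose $\mathcal Q$ has no non-zero proper ideal of morphisms stable under $\mathcal N\otimes-$. Then $Q\otimes M$ is projective for every $Q\in\mathcal Q$ and every finite-dimensional presheaf $M$ on $\mathcal Q$.
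\end{thm}

\begin{thm}[\cite{CST}]\label{thm:CST}
An algebra in a finite tensor category with no non-zero nilpotent ideals is a product of simple algebras, and is exact: the tensor product of a projective object with any module is a projective module.
\end{thm}

\subsection{Maximal forms}
Let $\cL$ be a form of $\cB$. An \emph{object} will mean a formal direct sum of words. A \emph{morphism} will mean any morphism of $\cB$ between the underlying objects, and we call it \emph{integral} if it lies in $\cL$. The trace pairing is non-degenerate, so $\|f\|=\inf\{|\lambda|:f\in\lambda\cL\}$ is a norm. Braiding and bending strands are isometries.

An \emph{extension} of $\cL$ is a form with possibly more colours and more integral morphisms. We call $\cL$ \emph{maximal} if it has no proper extension with the same colours. By Zorn's lemma every form has a maximal extension. Extending a maximal form does not change the norms of morphisms between old objects.

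\begin{lem}\label{lem:mult}
In a maximal form, a morphism $f:\one\to W$ is integral if and only if $h\circ f^{\otimes m}\in\cO$ for all $m$ and all $h\in\cL(W^{\otimes m},\one)$. The integral morphisms are exactly those of norm at most $1$, and $\|f\otimes g\|=\|f\|\,\|g\|$ for all morphisms $f,g$.
\end{lem}
\begin{proof}
A closed graph with coupons in $\cL\cup\{f\}$ can be isotoped to the shape $h\circ f^{\otimes m}$. So the condition says that $f$ can be adjoined to $\cL$, which gives the first claim. Hence
\[\|f\|=\sup_{m,h}|h\circ f^{\otimes m}|^{1/m},\]
which gives the second. For the last we bend $f,g$ to have source $\one$. The scalar $(h f^{\otimes m})^{m'}(h'g^{\otimes m'})^{m}$ equals $h''(f\otimes g)^{\otimes mm'}$ for an integral $h''$. Thus $\|f\otimes g\|\ge\|f\|\|g\|$, and the reverse inequality is clear.
\end{proof}

By (K1), the modules $\cL(W,W')$ of a maximal form are free of finite rank. The next lemma lets us create rigid objects at will.

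\begin{lem}\label{lem:adjoin}
Let $V\in\cB$. Let $S$ be a set of morphisms from objects of $\cL$ to $V$, and $G$ a set of morphisms from $V$ to objects of $\cL$. Suppose that $gs$ is integral for all $g\in G$, $s\in S$, and that $1_V$ is a $K$-linear combination of composites $sg$. Then $\cL$ has an extension with a new colour on $V$ in which $S$ and $G$ are integral.
\end{lem}
\begin{proof}
We must show that closed graphs with coupons in $\cL\cup S\cup G$ are integral. An edge of the new colour which is not a loop runs from some $s$ to some $g$. Sliding $s$ along it replaces the two coupons by $gs$. The value of the graph is additive in the colour of a loop. So loops can be recoloured by the simple summands of $V$, which underlie old colours. The condition on $1_V$ gives the spanning property.
\end{proof}

\section{Three estimates}\label{sec:est}

From now on $\cB$ is modular, of global dimension $D$. In this section $\cL$ is a maximal form. For $f:W\to W'$ put
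\[\delta(f)=\sup\{|\tr(fg)|:g\in\cL(W',W)\}.\]
This is unchanged by bending. Composing or tensoring $f$ with an integral morphism does not increase it. Our first estimate is the only place where modularity is used.

\begin{prop}\label{prop:depth}
We have $\delta(f)\ge c\|f\|$ for all $f$, where $c=|D|\,|p|^{1/(p-1)}$.
\end{prop}
\begin{proof}
We may assume $f:Y\to\one$. Let $V=\Hom(\one,Y)$, and let $R=\bigoplus R_m$ be the algebra of polynomial functions on $V$. Give $R_m$ the quotient norm for the surjection
\[\Hom(Y^{\otimes m},\one)\to R_m,\qquad h\mapsto(v\mapsto h\circ v^{\otimes m}),\]
and give $R$ the maximum norm. This norm is submultiplicative. We regard $f$ as an element of $R_1$.

Let $\pi\in\End(Y)$ be the projection onto the trivial isotypic component. By modularity, $D\pi$ is the sum over simple objects $L$ of $\dim L$ times the $L$-coloured meridian around $Y$. So $D\pi$ is integral. Suppose $h$ maps to $f^m\in R_m$, and choose a braid $\beta_\sigma$ lifting each $\sigma\in S_m$. Braids act on $V^{\otimes m}$ by permutations, so
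\[\sum_\sigma h\circ\beta_\sigma\circ\pi^{\otimes m}=m!\,f^{\otimes m}.\]
Since $|m!|\ge|p|^{m/(p-1)}$, Lemma~\ref{lem:mult} gives $\|h\|\ge c^m\|f\|^m$. Hence the spectral radius of $f$ in $R$ is at least $c\|f\|$.

The spectral radius is attained by a bounded multiplicative seminorm \cite[Theorem 1.3.1]{Berk}, that is, by a point of $V$ over a valued extension of $K$. The unit ball of $R$ is countably generated. So (K2) gives $v\in V$ with $|f\circ v|\ge c\|f\|$ and $|\phi(v)|\le\|\phi\|$ for all $\phi\in R$. By Lemma~\ref{lem:mult}, $v$ is integral.
\end{proof}

The second estimate says that the reduction has no non-constant rational functions.

\begin{lem}\label{lem:two}
For morphisms $y,y':W\to Z$ and $f,f':W'\to Z'$ we have
\[\|y'\otimes f'-y\otimes f\|\ge\|f'\|\,\dist(y',Ky).\]
\end{lem}
\begin{proof}
By bending we may take $W=W'=\one$. If $y,y'$ are dependent the claim follows from Lemma~\ref{lem:mult}. Otherwise, after modifying $f$ and rescaling, we may assume that $y,y'$ are orthonormal and $\|f'\|=1$.

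Suppose the left side is less than $1$. Then $y\otimes y'\otimes f'$ and $y'\otimes y\otimes f'$ both reduce to the reduction of $y\otimes y\otimes f$. So $\xi=y\otimes y'-y'\otimes y$ has $\|\xi\|<1$. Thus $\bar y,\bar y'$ commute in the graded ring $\bigoplus_m\bar\cL(\one,Z^{\otimes m})$, which has no homogeneous zero divisors. They are linearly independent, and a binary form over $\F$ is a product of linear forms. So they generate a polynomial ring.

After a braiding, $\xi^{\otimes m}$ is the image of an element
\[\sum_a e_a\otimes e_a'\in\cL(\one,Z^{\otimes m})\otimes_\cO\cL(\one,Z^{\otimes m}),\]
where $(e_a)$ is an orthonormal basis. This element reduces to $(\bar y\otimes\bar y'-\bar y'\otimes\bar y)^m\neq0$, so some $e'_a$ has norm $1$. The dual basis vector $e^a:Z^{\otimes m}\to\one$ has $\delta(e^a)=1$, so $\|e^a\|\le c^{-1}$. Contracting with it gives $1\le c^{-1}\|\xi\|^m$ for all $m$, a contradiction.
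\end{proof}

The third estimate is a bound on length.

\begin{lem}\label{lem:length}
Let $f_a:W_a\to L$ and $g_a:L\to Z_a$, for $1\le a\le r$, be morphisms with $\|g_af_a\|=1$ and $\|g_af_b\|<1$ for $a\ne b$. Then $r\le\FP(L)^2$.
\end{lem}
\begin{proof}
For a word $u$ in $\{1,\dots,r\}$, let $f_u$ and $g_u$ be the corresponding tensor products. Fix a word $w$ containing each letter $m$ times. For each rearrangement $u$ of $w$, choose a braid $\beta_u\in\End(L^{\otimes rm})$ carrying $w$ to $u$. By naturality and Lemma~\ref{lem:mult}, $\|g_v\beta_uf_w\|=\|g_vf_u\|$ equals $1$ if $v=u$, and is less than $1$ otherwise. So the $\beta_u$ are linearly independent, and
\[(rm)!/(m!)^r\le\dim\End(L^{\otimes rm})\le\FP(L)^{2rm}.\]
Take $rm$-th roots and let $m\to\infty$.
\end{proof}

\section{Existence of a deepest morphism}\label{sec:proj}

For a maximal form let $\delta_*=\inf\{\delta(f):\|f\|=1\}$. By Proposition~\ref{prop:depth} we have $c\le\delta_*\le1$. This section proves the following theorem.

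\begin{thm}\label{thm:attain}
Every form of $\cB$ has a maximal extension containing a morphism $\ep:Y\to\one$ with $\|\ep\|=1$ and $\delta(\ep)=\delta_*$.
\end{thm}

We first show that morphisms which nearly attain $\delta_*$ have a lifting property. We then use this to cut their sources down to bounded size.

\subsection{Lifting}
Fix a maximal form $\cL$. Choose $\ep_j:E_j\to\one$ of norm $1$ with $\delta(\ep_j)\to\delta_*$. Choose scalars $\lambda_j$ with $|\lambda_j|>\delta(\ep_j)/\delta_*$ and $|\lambda_j|\to1$.

\begin{lem}\label{lem:lift}
Let $F$ be a set of morphisms with target $Z$, and let $x:W\to Z$. Suppose that $\|hx\|\le1$ for every morphism $h$ satisfying $\|hf\|\le1$ for all $f\in F$. Then $\lambda_j^{-1}x\otimes\ep_j$ is a finite sum of morphisms $fs$ with $f\in F$ and $s$ integral.
\end{lem}
\begin{proof}
Suppose not. Functionals on $\Hom(W\otimes E_j,Z)$ are given by the trace pairing. So Hahn--Banach gives $h:Z\to W\otimes E_j$ with $|\tr(hfs)|\le\delta_*$ for all such $f,s$, and
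\[|\tr(h(x\otimes\ep_j))|\ge|\lambda_j|\delta_*>\delta(\ep_j).\]
The first condition says $\delta(hf)\le\delta_*$, so $\|hf\|\le1$. Hence $hx$ is integral, and $|\tr(hx\circ(1\otimes\ep_j))|\le\delta(\ep_j)$. This is a contradiction.
\end{proof}

\subsection{Minimal sieves}
Let $\ep:Y\to\one$ have norm $1$. A \emph{sieve} on $Y$ is a set of the form
\[S=\{s:W\to Y\ :\ \|s\|\le1\text{ and }\|gs\|\le1\text{ for all }g\in G\},\]
where $W$ ranges over all objects and $G$ is a set of morphisms out of $Y$. A sieve is closed under $\cO$-linear combinations and under precomposition with integral morphisms. It contains $(s,s'):W\oplus W'\to Y$ whenever it contains $s$ and $s'$. For $x:Y\to Z$ put $\|x\|_S=\sup_{s\in S}\|xs\|$. Call $S$ \emph{good} if $\|\ep\|_S=1$.

The reader may think of a minimal good sieve as a submodule with simple top $\one$.

\begin{lem}\label{lem:minimal}
Every good sieve contains a minimal good sieve.
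\end{lem}
\begin{proof}
Let $S$ be good. By Lemma~\ref{lem:mult}, Lemma~\ref{lem:lift} applies to $x=1_\one$ and $F=\ep S$. So the set of $s:E_j\to Y$ in $S$ with $\ep s=\lambda_j^{-1}\ep_j$ is non-empty. It is also bounded, closed and convex. By (K1), the intersection of a chain of good sieves contains such an $s$ for each $j$, and hence is good. Apply Zorn's lemma.
\end{proof}

Let $S$ be a minimal good sieve. Minimality will be used in the following form:
\begin{equation}\label{eq:min}
\text{if }0<t<\|x\|_S,\text{ then the sieve }\{s\in S:\|xs\|\le t\}\text{ is not good.}
\end{equation}
For $0<\theta<1$, call $h:Z\to Z'$ a \emph{$\theta$-distortion} if $\theta\|y\|\le\|hy\|\le\|y\|$ for all $y$ with target $Z$. An integral $h$ gives a $\theta$-distortion $h^+=(h,\pi1_Z):Z\to Z'\oplus Z$, where $|\pi|=\theta$.

We now come to the key lemma.

\begin{lem}\label{lem:split}
Let $x,x':Y\to Z$ be orthonormal for $\|\cdot\|_S$. For every $\theta<1$ there is a $\theta$-distortion $h$ such that $\|h\,\cdot\|_S$ is not proportional to $\|\cdot\|_S$ on $Kx+Kx'$.
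\end{lem}
\begin{proof}
Suppose, after renaming $\theta$, that all $\theta^3$-distortions preserve this norm up to a scalar. Let $|\pi|=\theta$ and $S_0=\{s\in S:\ep s=0\}$, and define $\|\cdot\|_{S_0}$ in the same way as $\|\cdot\|_S$.

\emph{Step 1: some $\theta$-distortion $h$ has $\|hx\|_{S_0}<\|hx\|_S$.}
Suppose not. Passing to $h^+$, we see that every integral $h$ with $\|hx\|_{S_0}\le\theta$ has $\|hx\|_S\le\theta$. Let $s\in S$, and apply Lemma~\ref{lem:lift} to $\pi^{-1}xs$ with $F=\{1_Z\}\cup\pi^{-1}xS_0$. We obtain $s_0\in S_0$ such that
\[s'=\lambda_j^{-1}s\otimes\ep_j-s_0\in S\]
satisfies $\|xs'\|\le\theta$. But $\|\ep s'\|=\|\ep s\|/|\lambda_j|$ can be made arbitrarily close to $1$. This contradicts \eqref{eq:min}.

Replace $x,x'$ by $hx,hx'$, rescaled so as to be orthonormal. Now $\|x\|_{S_0}<1$. Repeat the argument for $x'$, using a constant $\theta'<1$ larger than both $\theta$ and $\|x\|_{S_0}$, so that the inequality for $x$ persists. We may therefore assume
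\[\gamma:=\max(\theta,\|x\|_{S_0},\|x'\|_{S_0})<1,\]
and that all $\theta$-distortions still preserve the norm up to a scalar.

\emph{Step 2: a two-term relation.}
If $h$ is integral and $\|hx\|_S\le\theta$, then $\|h^+x\|_S=\theta$, and so $\|hx'\|_S\le\theta$. Write $\equiv$ for equality up to an error of norm at most $\gamma$. For $s\in S$, apply Lemma~\ref{lem:lift} to $\pi^{-1}x's$ with $F=\{1_Z\}\cup\pi^{-1}xS$. This gives $s_1\in S$ with $xs_1\equiv\lambda_j^{-1}x's\otimes\ep_j$. Both $s\otimes\ep s_1-\ep s\otimes s_1$ and $s\otimes\ep s-\ep s\otimes s$ lie in $S_0$. Hence
\[xs\otimes\ep s_1\equiv\ep s\otimes xs_1\equiv\lambda_j^{-1}\ep s\otimes x's\otimes\ep_j\equiv\lambda_j^{-1}x's\otimes\ep s\otimes\ep_j.\]
By Lemma~\ref{lem:two}, and letting $j\to\infty$, we get $\|\ep s\|\dist(x's,Kxs)\le\gamma$.

\emph{Step 3: the contradiction.}
For $s\in S$, the set $\{t\in K:\|x's-t\,xs\|\le\sqrt\gamma\}$ is a closed disc or all of $K$. Any finitely many of these sets meet: apply Step 2 to the direct sum of the corresponding $s$ with one further element for which $\|\ep s\|>\sqrt\gamma$. By spherical completeness they have a common point $t$. Then $\|x'-tx\|_S\le\sqrt\gamma<1$, contradicting orthonormality.
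\end{proof}

Let $V_S\subset Y$ be the sum in $\cB$ of the images of all $s\in S$.

\begin{prop}\label{prop:rank}
If $S$ is a minimal good sieve, then $\dim\Hom(V_S,L)\le\FP(L)^2$ for every object $L$.
\end{prop}
\begin{proof}
Let $\Phi\subset\Hom(Y,L)$ be a complement to the null space of $\|\cdot\|_S$, so that $\Phi\cong\Hom(V_S,L)$. Consider decompositions $\Phi=\bigoplus\Phi_a$ together with morphisms $g_a$ out of $L$, such that $\nu_a=\|g_a\,\cdot\|_S$ is a norm on $\Phi_a$ and
\[\nu_b(\varphi)<\nu_a(\varphi)\qquad\text{for }0\ne\varphi\in\Phi_a\text{ and }b\ne a.\]
One example is $\Phi$ itself with $g=1_L$. Choose one with as many non-zero summands as possible. By (K1) there is $\theta<1$ such that $\nu_b<\theta\nu_a$ on $\Phi_a\setminus0$ for all $b\neq a$.

Suppose $\dim\Phi_a\ge2$. Lemma~\ref{lem:split} gives a $\theta$-distortion $h$ such that $\nu'=\|hg_a\,\cdot\|_S$ is not proportional to $\nu_a$ on $\Phi_a$. Take a common orthogonal basis for these two norms. The ratios $\nu'/\nu_a$ on the basis lie in $[\theta,1]$ and are not all equal. Choose $\lambda\in K$ such that $|\lambda|$ lies between the extreme ratios and equals none of them. Split $\Phi_a$ according to whether the ratio is larger or smaller than $|\lambda|$. Use $\lambda^{-1}hg_a$ for the first part and $g_a$ for the second. Since $\nu'/|\lambda|\le\nu_a/\theta$, all the required inequalities hold. This contradicts maximality.

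So each $\Phi_a$ is a line $K\varphi_a$. Choose $s_a\in S$ with $\|g_a\varphi_as_a\|>\nu_b(\varphi_a)$ for all $b\neq a$. Apply Lemma~\ref{lem:length} to the $g_a$ and suitable multiples of the $\varphi_as_a$.
\end{proof}

\subsection{Attaining the infimum}

\begin{proof}[Proof of Theorem~\ref{thm:attain}]
We first arrange that $\delta_*$ does not decrease in any maximal extension. Choose a chain of maximal forms $\cL_1\subset\cL_2\subset\cdots$ extending the given form, such that $\delta_*(\cL_{n+1})$ is within a factor $1+1/n$ of the infimum over all maximal extensions of $\cL_n$. That infimum is at least $c$. The union $\cL$ is maximal and has the required property.

By Proposition~\ref{prop:rank}, we can choose $\ep:Y\to\one$ in $\cL$ and a minimal good sieve $S$ for which $V=V_S$ has the largest possible length. Fix $j$, and put $\rho=1_Y\otimes\ep_j$. The integral morphisms $s$ into $Y\otimes E_j$ with $\rho s\in S$ form a sieve. It contains $s\otimes1_{E_j}$ for $s\in S$, so it is good for $\ep\otimes\ep_j$. Let $S'$ be a minimal good sieve inside it. For every $x$ out of $Y$ we have
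\begin{equation}\label{eq:same}
\|x\rho\|_{S'}=\|x\|_S.
\end{equation}
Indeed $\rho S'\subset S$ gives one inequality, and a strict inequality would contradict \eqref{eq:min}.

Hence $\rho$ maps $V_{S'}$ onto $V$. By the choice of $V$, this map is an isomorphism. Put
\[g_j=(\ep\otimes1_{E_j})\circ(\rho|_{V_{S'}})^{-1}:V\to E_j.\]
Then $\ep_jg_j=\ep|_V$, and $\|g_j\|_S\le1$ by \eqref{eq:same}.

Apply Lemma~\ref{lem:adjoin} to $V$, the set $S$, and the set $G$ of all $g$ out of $V$ with $\|g\|_S\le1$. Pass to a maximal extension. There $\ep|_V$ has norm $1$, because $S$ is good. It factors integrally through every $\ep_j$, so $\delta(\ep|_V)\le\delta(\ep_j)\to\delta_*$. Since $\delta_*$ has not changed, we are done.
\end{proof}

\section{Existence of models}\label{sec:models}

\subsection{Modular categories}
Let $\cL$ and $\ep:Y\to\one$ be as in Theorem~\ref{thm:attain}. We now allow images of integral idempotents as objects. The morphisms with $\delta(f)\le\delta_*$ are integral and form a tensor ideal $I$ of $\cL$. Let $\cP$ consist of the objects $Q$ with $1_Q\in I$. It is closed under sums, summands, duals, and tensor products with arbitrary objects.

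\begin{prop}\label{prop:P}
Fix $\lambda_*\in K$ with $|\lambda_*|=\delta_*$.
\begin{enumerate}[(i)]
\item $\cP$ is non-zero.
\item For $Q\in\cP$ and any $W$, the pairing $\lambda_*^{-1}\tr:\cL(Q,W)\times\cL(W,Q)\to\cO$ is perfect.
\item For $Q\in\cP$, any $Z$, and any $f:W\to\one$ of norm $1$, composition with $1_Z\otimes f$ maps $\cL(Q,Z\otimes W)$ onto $\cL(Q,Z)$.
\item $\cP$ has finitely many indecomposable objects up to isomorphism.
\end{enumerate}
\end{prop}
\begin{proof}
(i) Apply Lemma~\ref{lem:lift} with $\ep_j=\ep$, $x=1_\one$ and $F=\{\ep\otimes\ep\}$. Finitely generated $\cO$-modules are closed, so $\ep=(\ep\otimes\ep)\Delta$ for some integral $\Delta:Y\to Y\otimes Y$. Then $e=(1\otimes\ep)\Delta$ lies in $I$ and satisfies $\ep e=\ep$, so $\bar e$ is not nilpotent. As $\cO$ is henselian, $e\,\cO[e]\subset I$ contains a non-zero idempotent.

(ii) For $f:Q\to W$ we have $\delta_*\|f\|\le\delta(f)\le\delta(1_Q)\|f\|\le\delta_*\|f\|$.

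(iii) By (ii), this map is dual to $u\mapsto u\otimes f$, which is an isometry by Lemma~\ref{lem:mult}.

(iv) Every non-zero object maps non-trivially to one of the finitely many simple objects $L$ of $\cB$. Suppose $Q_1,\dots,Q_n\in\cP$ are non-isomorphic indecomposables with $\Hom(Q_a,L)\neq0$, and let $Q$ be their sum. The $\bar\cL(Q,Q)$-module $M=\bar\cL(Q,L)$ has a composition series $M_1\supset\cdots\supset M_{r+1}=0$ with $r\ge n$.

Choose $\bar f_a\in M_a\setminus M_{a+1}$. By (ii), choose $\bar g_a\in\bar\cL(L,Q)=M^*$ vanishing on $M_{a+1}$ but not on $\bar f_a$. Then $\bar g_a\bar f_a\ne0$. For $b>a$, the morphism $\bar g_a\bar f_b$ pairs trivially with $\bar\cL(Q,Q)$, so it is zero. Lift these elements, and rescale them to $t^af_a$ and $t^{-a}g_a$ with $|t|$ slightly larger than $1$. Lemma~\ref{lem:length} gives $n\le\FP(L)^2$.
\end{proof}

\begin{cor}\label{cor:B}
Let $P$ be the sum of the indecomposables of $\cP$. Then $\cM=\operatorname{add}(\one\oplus P)$ is a braided model of $\cB$ over $K$.
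\end{cor}
\begin{proof}
Condition (a) is clear. Condition (b) holds because a non-zero tensor ideal of $\cB$ is all of $\cB$. Part (iii) with $Z=\one$ shows that every non-zero element generates $y(\one)$, so $y(\one)$ is simple.

Let $\bar f:Q_1\to Q_2$ be non-zero in $\bar\cP$, and bend it to a morphism $Q_2^*\otimes Q_1\to\one$. Part (iii) with $Z=Q$ shows that $1_Q$ factors through $1_{Q\otimes Q_2^*}\otimes\bar f$, for every $Q\in\cP$. So Theorem~\ref{thm:KMMZ} applies to $\bar\cP\subset\bar\cM$. Using the braiding, Lemma~\ref{lem:crit} gives (c).
\end{proof}

\subsection{\'Etale algebras}
Let $A\in\cB$ be a connected \'etale algebra. A \emph{lattice} in $A$ is a subpresheaf $A'$ of $\Hom(-,A)$ on $\cP$ whose values are finitely generated and spanning. It is an \emph{order} if it contains the image of the unit and is closed under multiplication. Orders exist: take $\one+\pi A''$ for any lattice $A''$ and small $\pi$.

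\begin{prop}\label{prop:A}
There is an order $A'$ whose reduction $\bar A$ is a simple exact algebra in $\cB_\F$. The free modules $A'$ and $A'\otimes P$ generate a model of $\cB_A$ with special fibre $(\cB_\F)_{\bar A}$.
\end{prop}
\begin{proof}
For an order $A'$, the module $A'(P\otimes P^*)$ is an order in the semisimple algebra $\End_A(A\otimes P)$. Orders containing a fixed one lie in its dual for the trace form. Also $P\otimes P^*$ contains every indecomposable of $\cP$. So a chain of orders in $A$ is bounded, and by (K1) the closure of its union is an order. Choose a maximal order $A'$.

Suppose $\bar A$ has a non-zero ideal of square zero. It is the image of some $\bar f:Q\to\bar A$ with $Q\in\cP$. Let $J\subset A'$ be the image of a lift $f$. By finite generation there is $\pi$ with $0<|\pi|<1$ such that
\[J^2\subset\pi^2A'\qquad\text{and}\qquad A'J\subset J+\pi^2A'.\]
Then $A'+\pi^{-1}J$ is a strictly larger order, which is impossible. By Theorem~\ref{thm:CST}, $\bar A$ is exact and is a product of simple algebras.

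The summands of sums of free modules $A'\otimes Q$ have finite free Hom modules. They reduce to the projective $\bar A$-modules. If $\bar A$ had two factors, the indecomposable ones would fall into two classes, each stable under tensoring with $\cP$, with no morphisms between them. This would decompose $\cB_A$ as a $\cB$-module category, contradicting connectedness. So $\bar A$ is simple.

Since $A'$ is commutative, the free module functor is monoidal. Conditions (a) and (b) follow. The presheaves in (c) are the $\bar A$-modules, with tensor product $\otimes_{\bar A}$. The unit $\bar A$ is simple, and $(\bar A\otimes P)\otimes_{\bar A}M=P\otimes M$ is projective by exactness, as is the product in the other order. Now apply Lemma~\ref{lem:crit}.
\end{proof}

\subsection{Descent and quantum groups}\label{sec:descent}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Extend scalars to $K$, and apply Theorem~\ref{thm:attain}, Corollary~\ref{cor:B} and Proposition~\ref{prop:A}.

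The resulting models are specified by finitely many matrices. These describe the algebra $\End(\one\oplus P)$, the object $P\otimes P$ with its action maps, the associativity, duality and braiding maps, the order $A'$, and the equivalences with $\cB$ and $\cB_A$. By Lemma~\ref{lem:crit}, the requirements on them are first-order conditions in the language of valued fields. Their parameters are the structure constants of $\cB$ and $A$, which lie in $\overline{\mathbb Q}_p$. By model completeness \cite{Robinson} there is a solution over $\overline{\mathbb Q}_p$. Its finitely many entries lie in a finite extension of $\mathbb Q_p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:wzw}]
The modular category $\cC(\mathfrak g,k)$ is the semisimplification of the category of tilting modules for Lusztig's quantum group at a root of unity \cite{Saw}. Let $U_\cO$ be the divided power form of this quantum group over $\cO$. As colours, take the Weyl modules over $U_\cO$ with highest weight in the fundamental alcove. Their generic fibres are the simple objects of $\cC(\mathfrak g,k)$.

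Let $\cL(W,W')$ be the image of $\Hom_{U_\cO}(W,W')$. These modules span, since words are finite free $\cO$-modules. The duality maps, braidings and twists are defined over $\cO$ \cite[Chapter 32]{Lus}. Finally $\cL(\one,\one)=\cO$. So $\cL$ is a form, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Non-existence of an abelian envelope}\label{sec:env}

We now work over $\mathbb C$. Let $\cE=\Ab(\cE_q)$, let $X$ be the generating object, and put $z=q-q^{-1}$. We recall the following from \cite{EMS}.
\begin{itemize}
\item $\cE_q$ is generated by the HOMFLYPT category $\mathcal H(q,a)$, where $a^2=-1$, together with an idempotent $\varpi\in\End(X\otimes X^*)$. Strands slide over $\varpi$.
\item The image $g$ of $\varpi$ satisfies $g\otimes g\cong\one$, $\dim g=1$ and $\Hom(\one,g)=0$.
\item The non-zero Hom spaces with $2r>0$ boundary points have dimension $2^{r-1}r!$.
\end{itemize}
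Let $T$ be the crossing with the left strand on top. Then $T-T^{-1}=z$, closing $T$ gives $a$, and $\dim X=d=2a/z$. The opposite drawing convention inverts $q$ and $a$, which affects nothing below.

\subsection{Isomeric objects}
An \emph{isomeric object} in a monoidal supercategory is the image of $X$ under an even monoidal functor from $\mathcal H(q,a)$, together with an odd endomorphism $c$ such that
\[c^2=1,\qquad c_1T=Tc_2,\]
and such that both closures of $c$ vanish. Here $c_1=c\otimes1$ and $c_2=1\otimes c$, which anticommute. It follows that
\begin{equation}\label{eq:Tc}
Tc_1=c_2T+z(c_1-c_2).
\end{equation}

\begin{lem}\label{lem:iso}
The category $\cE$ is the even part of a monoidal supercategory with odd unit $g$, in which $X$ is isomeric. Every isomeric object is the image of $X$ under a monoidal functor from $\cE_q$.
\end{lem}
\begin{proof}
The partial trace of $\varpi$ is $1/d\neq0$. So $X$ is a summand of $g\otimes X$, and hence $X\cong g\otimes X$. Thus $\Hom(g,X\otimes X^*)$ and $\Hom(X\otimes X^*,g)$ are one-dimensional.

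Passing over $g$ gives isomorphisms $W\otimes g\to g\otimes W$ which are natural for tangles. They are also natural for $\varpi$, by this multiplicity one property. So $g$ is central. Its self-braiding is the scalar by which the HOMFLYPT twist acts on $g\subset X\otimes X^*$, namely $a^2=-1$. This gives a braided functor $\mathrm{sVec}\to Z(\cE)$, and hence the super structure. The isomorphism $X\cong g\otimes X$ becomes $c$, normalised so that $c^2=1$. Sliding a strand over it gives $c_1T=Tc_2$.

Let $\mathcal U$ be the universal supercategory with an isomeric object, and draw $c$ as a token. Tokens slide under strands. By the Hecke relation they also slide over strands, modulo diagrams with fewer crossings. Define tokens on downward strands using rightward cups and caps. A leftward cup or cap is a rightward one composed with a crossing of either sign. Changing this sign costs a closure of $c$, which is zero, so tokens pass leftward cups and caps up to the factor $a^2$.

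By induction on crossings, each Hom space of $\mathcal U$ is therefore spanned by one reduced tangle for each matching, with at most one token at the end of each strand. Its even part has dimension at most $2^{r-1}r!$. The functor from the even part of $\mathcal U$ to $\cE_q$ is full, since $\varpi$ is a multiple of a cup-cap diagram with two tokens. By the dimension formula it is an isomorphism.
\end{proof}

\begin{remark}
With $a=1$, these relations describe Savage's quantum isomeric supercategory \cite{Sav}, up to mirror image. The sign $a^2$ acquired by a rotating token is what distinguishes it from $\cE_q$.
\end{remark}

\subsection{Raising the rank}
Put $U=\one\oplus g$ and $\widetilde X=U\oplus X$. We write $e$, $x$, $f$ for generalised elements of $\one$, $X$, $g$. Let $H_r$ be the Hecke algebra. The Hecke--Clifford algebra generated by the $T_i$ and $c_i$ is $G_r=\mathrm{Cl}_r\otimes H_r$ as a vector space \cite{Ol}.

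\begin{prop}\label{prop:sigma}
There is a faithful monoidal functor $\Sigma:\cE_q\to\cE$ with $\Sigma(X)=\widetilde X$. Closing a strand on the right in $\cE_q$ corresponds to closing with weight $a/q$ on $U$ and weight $q^{-2}$ on $X$.
\end{prop}
\begin{proof}
The usual direct sum of Hecke operators on $X'=\one\oplus X$ extends $T$ by
\[T(e\otimes e)=q\,e\otimes e,\qquad T(e\otimes x)=x\otimes e,\qquad T(x\otimes e)=e\otimes x+z\,x\otimes e.\]
Let $\widehat X=\mathrm{Cl}_1\otimes X'$, and write $\gamma$ for its formal token. Then $\widehat X^{\otimes r}=G_r\otimes_{H_r}X'^{\otimes r}$. The rules for moving $T_i$ past tokens involve only the positions $i$ and $i+1$. So $T_i$ acts through a single operator on $\widehat X\otimes\widehat X$, which satisfies the braid and Hecke--Clifford relations.

Let $N=(\gamma-c)X$, a $\gamma$-stable subobject with $\widehat X/N=\widetilde X$ and $f=\gamma e$. We claim that $T$ preserves $N\otimes\widehat X+\widehat X\otimes N$. It suffices to check this on the $\mathrm{Cl}_2$-generators $(\gamma_i-c_i)\xi$, where $\xi\in X'\otimes X'$ has its $i$-th factor in $X$. For $\xi\in X\otimes X$ the claim holds because $\gamma$ and $c$ satisfy the same relations with $T$. For mixed $\xi$ it follows from
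\[T(\gamma_2-c_2)(e\otimes x)=(\gamma_1-c_1)(x\otimes e)\]
and the quadratic relation.

So $T$ and $\gamma$ descend to $\widetilde X$. Using \eqref{eq:Tc}, the remaining values are
\begin{align*}
T(e\otimes f)&=q\,f\otimes e,& T(f\otimes e)&=q^{-1}e\otimes f+z\,f\otimes e,\\
T(x\otimes f)&=\pm f\otimes x\pm z\,cx\otimes e,& T(f\otimes x)&=\pm x\otimes f+z\,f\otimes x-z\,e\otimes cx,\\
T(f\otimes f)&=-q^{-1}f\otimes f-z\,e\otimes e,
\end{align*}
where $\pm$ denotes Koszul signs.

We use Brundan's presentation of $\mathcal H(q,a)$ \cite[Theorem 1.1]{Bru}. By it, two things remain to be checked. The mate of $T$ must be invertible. Then there is a unique right closure under which $T$ closes to $a$, and for it a loop must have value $d$.

Give $e,x,f$ the degrees $-1,0,1$. Up to terms lowering degree, $T$ is a direct sum of the Hecke operators $q$, $T|_{X\otimes X}$ and $-q^{-1}$. Its mate is therefore triangular with invertible diagonal blocks. For closure weights $w_e,w_x,w_f$, the conditions that $T$ closes to $a$ are
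\[qw_e=a,\qquad aw_x+zw_e=a,\qquad -q^{-1}w_f+z(w_e+dw_x)=a.\]
The one off-diagonal term is a closure of $c$, which vanishes. The solution is $w_e=w_f=a/q$ and $w_x=q^{-2}$. A loop has value $2a/q+q^{-2}d=d$, as required. Closures of the new token vanish because $\Hom(\one,g)=0$. Now Lemma~\ref{lem:iso} gives $\Sigma$.

The algebra $\End(X^{\otimes r})$ is spanned by words in the $T_i$ and $c_i$. These act in the original way on the summand $X^{\otimes r}\subset\widetilde X^{\otimes r}$, so $\Sigma$ is injective on this algebra. Every other non-zero Hom space is obtained from one of these by bending and crossing strands. Hence $\Sigma$ is faithful.
\end{proof}

\subsection{The obstruction}
Let $\mathsf A_r=\sum_{w\in S_r}(-q)^{-l(w)}T_w$ be the antisymmetriser. Let $F$ be a linear monoidal functor from $\cE_q$ to a tensor category. The cups and caps give an isomorphism from $F(X^{\otimes r})$ to its double dual, which restricts to the image of $F(\mathsf A_r)$. Let $h_r\in\mathbb C$ be the right trace of this restriction, and put
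\[h_F(u)=\sum_{r\ge0}h_ru^r=1+du+\cdots.\]
This series is unchanged when $F$ is composed with an exact monoidal functor.

\begin{lem}\label{lem:series}
If $q^2$ has finite order $\ell\ge3$, there is a non-constant polynomial $m$ such that
\[h_{F\Sigma}(u)=m(au/q)\,h_F(q^{-2}u)\]
for every $F$.
\end{lem}
\begin{proof}
On $U\otimes X$, the operator $T$ is the flip plus terms lying in $U\otimes X$. So by triangularity
\[\widetilde X^{\otimes r}\cong\bigoplus_{i+j=r}H_r\otimes_{H_i\otimes H_j}(U^{\otimes i}\otimes X^{\otimes j}).\]
On the $(i,j)$ summand, $\mathsf A_r$ is the composite of a split epimorphism, the map $\mathsf A_i\otimes\mathsf A_j$, and a split monomorphism. The image of $\mathsf A_i$ on $U^{\otimes i}$ is a sum of some number $m_i$ of copies of $\one$ and $g$, each of dimension $1$. With the weights of Proposition~\ref{prop:sigma}, we get the formula for $m(u)=\sum m_iu^i=1+2u+\cdots$.

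It remains to show that $m_i=0$ for $i>\ell$. Filter $U^{\otimes i}$ by the number $n$ of factors $f$. The $n$-th graded piece is induced from the character of $H_{i-n}\otimes H_n$ with eigenvalues $q$ and $-q^{-1}$. The top two pieces together form a quotient, as a direct sum, since $T$ changes $n$ only by $0$ or $-2$. On them $\mathsf A_i$ vanishes, because $\sum_{w\in S_n}q^{-2l(w)}=0$ for $n\ge\ell$.

So the image of $\mathsf A_i$ lies in the part with $n\le i-2$. On this image all generators of $H_i$ act by $-q^{-1}$. Since $q\ne-q^{-1}$, Frobenius reciprocity shows that the pieces with $i-n\ge2$ contain no non-zero vector with this property. Hence the image is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:env}]
Suppose that $F$ is an abelian envelope, and extend it to $\cE$. Then $F\Sigma$ is faithful, so it factors through $F$ by an exact monoidal functor. Hence $h_{F\Sigma}=h_F$, that is,
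\[h_F(u)=m(au/q)\,h_F(q^{-2}u).\]
Iterating $\ell$ times and cancelling the invertible series $h_F(u)$ gives
\[\prod_{n=0}^{\ell-1}m(aq^{-1-2n}u)=1.\]
This is impossible for a non-constant polynomial $m$.
\end{proof}

\end{document}
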